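# Aleksandrov–Bakelman–Pucci and Krylov estimates for stable operators with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove elliptic and parabolic Aleksandrov–Bakelman–Pucci (ABP) estimates with an $L^p$ right-hand side for all symmetric stable operators of order $2s$, with arbitrary dependence on the point. The estimates are affine invariant. The exponent and the constant do not depend on any ellipticity ratio, and they stay bounded as $s\to1$. We deduce an Aleksandrov estimate for the fractional Monge–Ampère operator, Krylov's estimate for stable stochastic integrals, and weak existence for stable-driven SDEs with a bounded, measurable, uniformly nondegenerate matrix coefficient.

## 1. Introduction

### 1.1. The problem and previous results

Consider
$$Lu(x)=(1-s)\int_{\mathbb R^n}\big(u(x+y)+u(x-y)-2u(x)\big)\frac{a(x,y)}{|y|^{n+2s}}\,dy,\qquad \lambda\le a\le\Lambda,$$
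with $a$ merely measurable. Suppose that $Lu\ge-f$ in the unit ball and $u\le0$ outside. For which kernels is
$$\sup u\le C\|f\|_{L^p}\quad\text{for some }p<\infty\,?\tag{1.1}$$
Guillen and Schwab raised this problem in [GS, Question 1.1 and §2.3]. The best previous results are the following.

- The ABP-type estimate of Caffarelli and Silvestre [CS] holds for all these kernels. It involves suprema of $f$ over cubes and does not give (1.1).
- For the quadratic kernels $a=y^TA(x)y/|y|^2$, Guillen and Schwab [GS] proved $\sup u\le C\|f\|_\infty^{1-s}\|f\|_n^{s}$. Kitano [K1, K2] proved (1.1) for these kernels. The proofs use a Riesz potential to reduce to a second-order equation, which requires the quadratic form of $a$.
- Jiang and Xu [JX] showed that (1.1) fails in general, for every finite $p$. Their kernel depends on $|y|$.
- $L^p$ estimates are known when the kernel is Dini continuous in $x$ (Ryu [R]), or when there is a uniformly elliptic second-order part (Mou and Święch [MS]).

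This leaves open the scale-invariant, or *stable*, operators, where $a=a(x,y/|y|)$. To our knowledge, (1.1) was unknown even for linear deformations of the fractional Laplacian by a measurable uniformly elliptic matrix $A(x)$.

The probabilistic form of the problem is to extend Krylov's occupation estimate and weak existence theorem [Kr] from Brownian to stable noise. Kurenok [Ku] treats dimension one, and Kühn [Kü] gives existence results for certain discontinuous symbols. We know of no such result for general measurable matrix coefficients.

We solve both problems for all symmetric stable operators, including those with singular kernels.

### 1.2. Results

Let $n\ge2$ and $0<s_0\le s<1$. A constant is *universal* if it depends only on $n$ and $s_0$. The letter $C$ and the symbol $\asymp$ refer to universal constants. Let $S$ be the unit sphere, with normalized measure $d\theta$. For $e\in S$ put
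$$\Theta_eu(x)=\gamma_s\int_0^\infty\frac{u(x+re)+u(x-re)-2u(x)}{r^{1+2s}}\,dr,\qquad \gamma_s=\frac{\Gamma(1+2s)\sin \pi s}{\pi}\asymp1-s .$$
This operator has Fourier symbol $-|e\cdot\xi|^{2s}$. For a finite measure $\nu\ge0$ on $S$ put
$$\psi(\xi)=\int_S|e\cdot\xi|^{2s}\,\nu(de),\qquad L_\psi=\int_S\Theta_e\,\nu(de).$$
The operator depends only on $\psi$. The cone $\mathcal S$ of all such $\psi$ is invariant under linear substitutions. The role of the determinant is played by
$$D(\psi)=\Big(\int_S\psi^{-n/2s}\,d\theta\Big)^{-2s/n}=\Big(\frac{|\{|\xi|\le1\}|}{|\{\psi\le1\}|}\Big)^{2s/n}.$$
We have $\min_S\psi\le D(\psi)\le\nu(S)$ and $D(\psi\circ A)=|\det A|^{2s/n}D(\psi)$. Also, $D(\psi)>0$ exactly when $\psi>0$ on $S$.

Let $\Omega\subset\mathbb R^n$ be bounded and open, with convex hull $\widehat\Omega$, and let $Q=(0,T)\times\Omega$. **There are universal $p<\infty$ and $C$ such that Theorems A–C hold with**
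$$C_\Omega=C\,|\widehat\Omega|^{\frac{2s}n-\frac1p},\qquad C_Q=C\,T^{\frac1{n+1}-\frac1p}\,|\widehat\Omega|^{\frac{2s}{n+1}-\frac1p}.$$

**Theorem A (elliptic estimate).** *Let $0\le f\in L^p(\Omega)$. Assume one of the following.*

*(i) $u\in C_b(\mathbb R^n)\cap C^2(\Omega)$, and for a.e. $x\in\Omega$ there is $\psi_x\in\mathcal S$ with $D(\psi_x)>0$ and $L_{\psi_x}u(x)\ge-D(\psi_x)f(x)$.*

*(ii) $u$ is bounded and upper semicontinuous on $\mathbb R^n$, $f$ is continuous, and $\sup_{D(\psi)=1}L_\psi u\ge-f$ in $\Omega$ in the viscosity sense.*

*Then*
$$\sup_\Omega u\le\sup_{\mathbb R^n\setminus\Omega}u+C_\Omega\|f\|_{L^p(\Omega)}.$$

**Theorem B (parabolic estimate).** *Let $u\in C_b([0,T]\times\mathbb R^n)\cap C^{1,2}(Q)$ and $0\le f\in L^p(Q)$. Suppose that for a.e. $z\in Q$ there is $\psi_z\in\mathcal S$ with $D(\psi_z)>0$ and*
$$\partial_tu(z)-L_{\psi_z}u(z)\le D(\psi_z)^{n/(n+1)}f(z).$$
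*If $u\le0$ for $t=0$ and for $x\notin\Omega$, then $u\le C_Q\|f\|_{L^p(Q)}$.*

**Theorem C (Krylov's estimate and weak existence).** *Let $Z$ be a Lévy process with $\mathbb Ee^{i\xi\cdot Z_t}=e^{-t\psi(\xi)}$, where $\psi\in\mathcal S$ and $D(\psi)=1$.*

*(i) Let $X_t=x+\int_0^t\sigma_r\,dZ_r$, where $\sigma$ is a locally bounded predictable $n\times n$ matrix process. Let $\tau$ be the exit time from $\Omega$. For Borel $f,g\ge0$,*
$$\mathbb E\int_0^{T\wedge\tau}|\det\sigma_t|^{\frac{2s}{n+1}}f(t,X_t)\,dt\le C_Q\|f\|_{L^p(Q)},\qquad \mathbb E\int_0^{\tau}|\det\sigma_t|^{\frac{2s}{n}}g(X_t)\,dt\le C_\Omega\|g\|_{L^p(\Omega)}.$$

*(ii) If $\sigma(t,x)$ is bounded and Borel with $\inf|\det\sigma|>0$, then $dX_t=\sigma(t,X_{t-})\,dZ_t$ has a weak solution from every starting point.*

Theorem A has the following special cases.

1. Estimate (1.1) holds with constant $C/\lambda$ whenever $a=a(x,y/|y|)\ge\lambda$, independently of $\Lambda$. By [JX], homogeneity in $y$ cannot be omitted.
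2. It covers singular operators such as $\sum_ia_i(x)\Theta_{e_i}$, for which $D\asymp(a_1\cdots a_n)^{1/n}$.
3. Let $\mathcal D_su=\inf_{\det A=1}L_{|A\xi|^{2s}}u$ be the fractional Monge–Ampère operator of Caffarelli and Charro [CC]. If $\mathcal D_su\le f$ in $\Omega$ and $u\ge0$ outside, then $u\ge-C_\Omega\|f\|_p$. The same holds for the nonlocal 2-Hessian operator of [CGS], whose matrices have $\det A\ge1$ by [CGS, Lemma 3.4].

We do not determine the optimal $p$, and we make no claim of uniqueness in Theorem C.

### 1.3. Method

Charro, González and Soria-Carro [CGS] show that a degenerate infimum of deformed fractional Laplacians is in effect uniformly elliptic. They write the operators as Gaussian averages of a $2s$-homogeneous function, and move a degenerate covariance $M$ to $\tau M+\delta I$. They control this move by Gaussian convolution and a one-sided bound on second differences, which is a hypothesis on the solution.

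We apply their argument to the *symbol*, where that bound is automatic. It shows that after a linear change of variables every nondegenerate stable operator has ellipticity ratio at most $2^n$ (Lemma 2.1, whose conclusion is related to Lewis's position [L]). This allows an iteration that changes coordinates at every step and never loses ellipticity.

The iteration proves a reverse Hölder inequality for adjoint supersolutions. Such an object can concentrate only where its coefficient moves away from a reference coefficient. Wherever that happens, updating the reference gains a fixed fraction of the mass.

The link between ABP and reverse Hölder inequalities goes back to Fabes and Stroock [FS]. The principle that a PDE constraint forbids concentration in a fixed elliptic direction is due to De Philippis and Rindler [DR]. Gennaioli and Rindler [GR] obtain higher integrability for first-order differential constraints and finite-dimensional elliptic cones, with an exponent that depends on the cone. Here the constraint is nonlocal, and the cone is infinite-dimensional and contains degenerate elements. We use none of these results in the proofs.

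## 2. The cone of coefficients

Let $\mathcal C=[0,\infty)\times\mathcal S\subset\mathbb R\times L^1(S)$. For $c=(a,\psi)$ put
$$|c|=|a|+\|\psi\|_{L^1(S)},\qquad P_c=a\,\partial_t+L_\psi,\qquad F(c)=\big(aD(\psi)^n\big)^{1/(n+1)}.$$
Since $1/n\le\int_S|e\cdot\theta|^{2s}d\theta\le1$, we have $\|\psi\|_{L^1(S)}\le\nu(S)\le n\|\psi\|_{L^1(S)}$. By weak compactness of measures, $\mathcal C$ is closed and $\{c\in\mathcal C:|c|=1\}$ is compact.

If the spatial Fourier transform of a smooth function $w$ is bounded and decays rapidly, then $c\mapsto P_cw(z)$ is a bounded linear functional. It therefore commutes with integrals in $c$.

Call $b=(1,\psi_0)$ *normalized* if $\nu_0(S)=1$ and $\psi_0\ge2^{-n}$ on $S$. Then also $\psi_0\le1$ on $S$.

**Lemma 2.1.** *If $\psi\in\mathcal S$ is positive on $S$, then $(1,\psi\circ A)$ is normalized for some invertible $A$.*

*Proof.* For real $x,y$ we have $|x+y|^{2s}+|x-y|^{2s}\le2(x^2+y^2)^s\le2|x|^{2s}+2|y|^{2s}$. Hence
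$$\psi(\xi+\eta)+\psi(\xi-\eta)-2\psi(\xi)\le2\psi(\eta).$$
Let $G(M)$ be the mean of $\psi$ under the centered Gaussian with covariance $M\ge0$. Covariances add under convolution, and centered Gaussians are symmetric. Therefore
$$G(M+M')\le G(M)+G(M').$$
The function $G$ is continuous and coercive, so it has a minimum on $\{\det M=1\}$. After a linear substitution the minimum is at $I$.

Fix $v\in S$, and put $\delta=2^{-1/s}$ and $\tau=\delta^{1-n}-\delta$. Then $\det(\tau\,v\otimes v+\delta I)=1$, so
$$G(I)\le\tau^sG(v\otimes v)+\delta^sG(I)\le2^{n-1}G(v\otimes v)+\tfrac12G(I).$$
Let $\mu$ be the $2s$-th absolute moment of a standard normal variable. Then $G(v\otimes v)=\mu\psi(v)$ and $G(I)=\mu\nu(S)$. Thus $\psi(v)\ge2^{-n}\nu(S)$. A dilation makes $\nu(S)=1$. ∎

For $b=(a_0,\psi_0)$ with $F(b)>0$, let $\ell_b(c)=\frac d{dh}F(b+hc)|_{h=0}$. This functional is unchanged when $b$ is multiplied by a positive number.

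To compute it, define a probability on $\{*\}\cup S$. Give $*$ mass $1/(n+1)$, and distribute the rest proportionally to $\psi_0^{-n/2s}d\theta$. Put $Y_c(*)=a/a_0$, and $Y_c=\psi/\psi_0$ on $S$. Differentiation and Jensen's inequality give
$$\ell_b(c)=F(b)\,\mathbb EY_c,\qquad F(c)\le F(b)\,e^{\mathbb E\log Y_c}\le F(b)\big(\mathbb E\sqrt{Y_c}\big)^2\le\ell_b(c).\tag{2.1}$$
In particular $\ell_b(b)=F(b)$. Taking $b=c+h(1,|\xi|^{2s})$ with $h\downarrow0$, we get $\ell_b(c)\le F(b)\downarrow F(c)$. Hence
$$F=\inf_b\ell_b\quad\text{on }\mathcal C.\tag{2.2}$$

Call $b$ *balanced* if $a_0\asymp1$ and $\psi_0\asymp1$ on $S$. In that case $\ell_b(c)\asymp|c|$ on $\mathcal C$. A normalized $b$ is balanced and has $F(b)\le1$.

**Lemma 2.2.** *Let $b$ be normalized, $\hat b=b/F(b)$, $0\ne c\in\mathcal C$ and $m=\ell_b(c)$. Then $b'=\frac12(\hat b+c/m)$ is balanced, and*
$$\ell_{b'}(c)\le m-\frac{|c-m\hat b|^2}{Cm}.$$

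*Proof.* We may assume $m=1$. Then $|c|\le C$, so $b'$ is balanced. Use (2.1) with base point $\hat b$. Put $Y=Y_{b'}=(1+Y_c)/2$ and $u=\mathbb E\sqrt Y$. Then $\mathbb EY=1$ and $F(b')\le u^2$. By Cauchy–Schwarz,
$$(\mathbb E|Y-1|)^2\le\mathbb E(\sqrt Y-1)^2\;\mathbb E(\sqrt Y+1)^2=4(1-u^2).$$
Since $\ell_{b'}(\hat b)\ge F(\hat b)=1$,
$$\ell_{b'}(c)=2F(b')-\ell_{b'}(\hat b)\le2u^2-1\le1-\tfrac12(\mathbb E|Y-1|)^2.$$
Finally, $\mathbb E|Y-1|\asymp|c-\hat b|$. ∎

**Changes of variables.** Let $\Phi(t,x)=(\lambda t,Ax)$, with $\lambda>0$ and $A$ invertible. Put $\Phi^*c=(a/\lambda,\psi\circ A^{-T})$ and $j_\Phi=(\lambda|\det A|^{2s})^{-1/(n+1)}$. Then
$$(P_c\varphi)\circ\Phi=P_{\Phi^*c}(\varphi\circ\Phi),\qquad F(\Phi^*c)=j_\Phi F(c),\qquad \ell_{\Phi^*b}(\Phi^*c)=j_\Phi\ell_b(c).\tag{2.3}$$

## 3. Estimates for a normalized operator

For $z=(t,x)$ let $\|z\|=\max(|t|^{1/2},|x|^s)$. This defines a translation-invariant metric on $\mathbb R^{1+n}$, with balls $B_r(z)$ and dilations $(t,x)\mapsto(r^2t,r^{1/s}x)$. Write $B_r=B_r(0)$. In Sections 3 and 4 we normalize Lebesgue measure on $\mathbb R^{1+n}$ so that $|B_r|=r^N$, where $N=2+n/s$. Set
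$$\beta=\frac{s_0^2}{2n+2},\qquad p_0=\frac{4n}{\beta}.$$

**Proposition 3.1.** *Let $b$ be normalized and $f\in C_c^\infty(B_4)$. There is $w\in C_b^\infty(\mathbb R^{1+n})$, with bounded and rapidly decreasing spatial Fourier transform, such that $P_bw=-f$ and the following hold.*

*(a) For $|t|<1$, $|w(t,x)|\le C\|f\|_{p_0}$ and $|w(t,x+y)-w(t,x)|\le C|y|^s\|f\|_{p_0}$.*

*(b) Suppose $0\le f\le1$ and $f=1$ on $B_r(z_0)$. For $\rho\le\frac12$, $z\in B_{\rho r}(z_0)$ and $c\in\mathcal C$,*
$$|P_cw(z)-P_cw(z_0)|\le C\rho^{1/4}|c|.$$

*(c) For each $\varepsilon>0$ there are functions $H,H_\varepsilon\ge0$, with $\|H\|_{p_0}\le C\|f\|_{p_0}$ and $\|H_\varepsilon\|_{p_0}\le C_\varepsilon\|f\|_{p_0}$, such that for all $c,c'\in\mathcal C$,*
$$|P_cw|\le|c|H,\qquad|P_cw-P_{c'}w|\le\varepsilon(|c|+|c'|)H+|c-c'|H_\varepsilon.$$
*Here $C_\varepsilon$ depends only on $n,s_0,\varepsilon$.*

*Proof.* Let $h_\tau$ be the probability density with Fourier transform $e^{-\tau\psi_0}$, and set
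$$w(t,\cdot)=\int_0^\infty h_\tau*f(t+\tau,\cdot)\,d\tau.$$
The Fourier transform in $x$ gives $P_bw=-f$ and the stated decay.

*Step 1: the heat kernel.* Write $\|u\|_{(\kappa)}=\int(1+|x|^\kappa)|u|\,dx$. We claim that
$$\|\nabla^jh_1\|_\infty+\|\nabla^jh_1\|_{(s)}\le C\qquad(j\le2).\tag{3.1}$$
Split $\psi_0=\psi'+\psi''$, where
$$\psi'(\xi)=2\gamma_s\int_S\int_0^1\frac{1-\cos(re\cdot\xi)}{r^{1+2s}}\,dr\,\nu_0(de).$$
All derivatives of $\psi'$ of order at least two are bounded by $C$. Also $\nabla\psi'(0)=0$ and $\psi'\ge2^{-n}|\xi|^{2s}-C$. So $e^{-\psi'}$ is a Schwartz function with universal seminorm bounds.

The factor $e^{-\psi''}$ is the Fourier transform of a compound Poisson law. By subadditivity of $|x|^s$, its $s$-th moment is at most $2\gamma_s\int_1^\infty r^{-1-s}dr\le C$. Convolving the two factors proves (3.1).

By (3.1) and scaling,
$$\|h_\tau\|_{p_0'}\le C\tau^{-\frac n{2sp_0}},\qquad\|h_\tau(\cdot+y)-h_\tau\|_{p_0'}\le C|y|^s\tau^{-\frac12-\frac n{2sp_0}}.$$
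For $|t|<1$ only $\tau<17$ contributes to $w$. Since $(\frac12+\frac n{2sp_0})p_0'\le\frac34$, Hölder's inequality in $x$ and $\tau$ gives (a).

*Step 2: singular kernels.* In the definition of $\Theta_eh_1$, use Taylor's formula for $r\le1$. For $r>1$ use $\|h_1(\cdot\pm re)\|_{(s)}\le Cr^s$. This gives $\|\Theta_eh_1\|_{(s)}\le C$.

The symbol of $\Theta_e-\Theta_{e'}$ is bounded by $2|e-e'|^s|\xi|^{2s}$, so $\|(\Theta_e-\Theta_{e'})h_1\|_\infty\le C|e-e'|^s$. Splitting the integral at $|x|=R\ge1$ yields
$$\|(\Theta_e-\Theta_{e'})h_1\|_{(s/2)}\le C|e-e'|^sR^{n+s/2}+CR^{-s/2}.$$
With $R=(|e-e'|/2)^{-s/(n+s)}$, the right side is at most $C|e-e'|^\beta$.

Let $\Lambda$ denote either $\Theta_e$ or $|e-e'|^{-\beta}(\Theta_e-\Theta_{e'})$, and put $k_\tau=\Lambda h_\tau$. Then $k_\tau$ is even and has integral zero, and $\|k_1\|_{(s/2)}\le C$. We have $\nabla k_\tau=k_{\tau/2}*\nabla h_{\tau/2}$ and $\partial_\tau k_\tau=k_{\tau/2}*L_{\psi_0}h_{\tau/2}$. Scaling therefore gives
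$$\int|x|^{s/2}|k_\tau|\,dx\le C\tau^{-3/4},\qquad\|\nabla k_\tau\|_1\le C\tau^{-1-\frac1{2s}},\qquad\|\partial_\tau k_\tau\|_1\le C\tau^{-2}.$$

Put $k(\tau,x)=k_\tau(x)1_{\tau>0}$. We claim that
$$\int_{\|z\|\ge r}|k(z+y)-k(z)|\,dz\le C\rho^{1/4}\qquad(\|y\|\le\rho r,\ \rho\le\tfrac12).\tag{3.2}$$
Since $k$ is homogeneous of degree $-N$, we may take $r=1$. The region $\tau\ge\rho$ contributes at most
$$C\int_\rho^\infty\big(\rho^2\tau^{-2}+\rho^{1/s}\tau^{-1-\frac1{2s}}\big)\,d\tau\le C\rho^{1/2}.$$
In the region $\tau<\rho$, the integrand vanishes unless $\tau>-\rho^2$. In that case both spatial arguments have length at least $\frac12$, and both time arguments are at most $2\rho$. So this region contributes at most $C\int_0^{2\rho}\tau^{-3/4}d\tau$. This proves (3.2).

*Step 3: proof of (b).* As an iterated integral,
$$\Lambda w(z)=\int dt'\int k(z'-z)f(z')\,dx'.$$
Because $\int k_\tau=0$, we may replace $f$ by $f-1$. Now (3.2) bounds $|\Theta_ew(z)-\Theta_ew(z_0)|$ by $C\rho^{1/4}$. The identity $\partial_tw=-f-L_{\psi_0}w$ gives the same bound for $\partial_tw$. This proves (b).

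*Step 4: proof of (c).* The map $f\mapsto\Lambda w$ is defined for every $f\in C_c^\infty$. It is bounded on $L^2$, because the symbol of $\Lambda$ is bounded by $C\psi_0$.

The Calderón–Zygmund theorem [St, Ch. I, §5] says that an $L^2$-bounded convolution operator satisfying Hörmander's condition (3.2) is bounded on $L^r$ for $1<r\le2$. By duality it is bounded for all $1<r<\infty$. Thus $\|\Lambda w\|_{p_0}\le C\|f\|_{p_0}$, and the same follows for $\partial_tw$.

Since $\beta-2(n-1)/p_0>\beta/2$, the fractional Sobolev embedding on $S$ gives, for continuous $g$,
$$\|g\|_{C^{\beta/2}(S)}^{p_0}\le C\int_S|g|^{p_0}+C\int_S\int_S\frac{|g(e)-g(e')|^{p_0}}{|e-e'|^{\beta p_0}}\,de\,de'.$$
Apply this to $g(e)=\Theta_ew(z)$ and integrate in $z$. It follows that
$$H(z)=n\big(|\partial_tw(z)|+\|e\mapsto\Theta_ew(z)\|_{C^{\beta/2}(S)}\big)$$
satisfies $\|H\|_{p_0}\le C\|f\|_{p_0}$. Clearly $|P_cw|\le|c|H$.

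Let $\mathcal J_l(e,\theta)=(e\cdot\theta)^{2l}/\int_S\theta_1^{2l}d\theta$. As $l\to\infty$, this probability density concentrates at $\theta=\pm e$. Given $\psi$ with measure $\nu$, let $\psi_l$ be the symbol of the measure $\big(\int\mathcal J_l(e,\theta)\,\nu(de)\big)d\theta$. Since $\Theta_{-e}=\Theta_e$, we can choose $l=l(n,s_0,\varepsilon)$ so that
$$|L_\psi w-L_{\psi_l}w|\le\varepsilon\|\psi\|_{L^1(S)}H.$$

For $e,\xi\in S$, the integral $\int_S\mathcal J_l(e,\theta)|\theta\cdot\xi|^{2s}d\theta$ is symmetric in $e$ and $\xi$, by the reflection that exchanges them. Therefore $\psi_l(\xi)=\int_S\mathcal J_l(\xi,\theta)\psi(\theta)\,d\theta$ on $S$. Expanding this polynomial in $\xi$,
$$L_{\psi_l}w=\sum_{|\mu|=2l}t_\mu(\psi)\,R_\mu L_{|\xi|^{2s}}w.$$
Here $t_\mu$ is linear with $|t_\mu(\psi)|\le C_l\|\psi\|_{L^1(S)}$. The operator $R_\mu$ has multiplier $\xi^\mu/|\xi|^{2l}$, so up to sign it is a product of Riesz transforms. Then (c) holds with
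$$H_\varepsilon=|\partial_tw|+C_l\sum_\mu|R_\mu L_{|\xi|^{2s}}w|.\qquad∎$$

## 4. A reverse Hölder inequality

Let $U\subset\mathbb R^{1+n}$ be bounded and open. A bounded continuous field $c:U\to\mathcal C$ is *excessive* in $U$ if
$$\int_U(P_{c(z)}\varphi)(z)\,dz\le0\qquad\text{for all }0\le\varphi\in C_c^\infty(U).$$
Since $P_c\varphi\ge0$ wherever $\varphi=0$, this property passes to open subsets. By (2.3), it is preserved under $c\mapsto\Phi^*c(z_0+\Phi\,\cdot)$.

Let $B'=\{|t|<\frac14,\ |x|<\frac14\}$.

**Theorem 4.1.** *There is a universal $q>1$ such that every field $c$ excessive in $B_1$ satisfies*
$$\|F(c)\|_{L^q(B')}\le C\int_{B_1}|c|.$$

Fix a smooth $\zeta$ with $1_{B'}\le\zeta\le1$, supported in $\{|t|\le\frac12,\ |x|\le\frac12\}$. Put $\alpha=\int\zeta$. Lipschitz constants below refer to the metric $\|\cdot\|$.

**Lemma 4.2 (one step).** *There are universal $\delta\in(0,\frac12]$ and $C_*\ge1$ with the following property. Let $b$ be normalized and $c$ excessive in $B_1$. Suppose that $m=\ell_b(c)$ has $\int_{B_1}m=1$. Then there are at most countably many balls $B^j=B_{3r_j}(z_j)\subset B_1$, functions $\omega_j\ge0$ and balanced coefficients $b_j$ such that:*

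*(i) $\sum_j1_{B^j}\le C_*$ and $\int_{B^j}m\le C_*|B^j|$;*

*(ii) $\omega_j$ is $C_*/r_j$-Lipschitz and vanishes outside $B_{2r_j}(z_j)$, and $\sum_j\omega_j=\zeta$ on $\{m>C_*\}$;*

*(iii) $\displaystyle\sum_j\int\omega_j\,\ell_{b_j}(c)\le(1-\delta)\int\zeta m+\frac{\delta\alpha}8$.*

*Proof.* We will choose $K$ large, then $\rho\le\frac1{20}$ small, then $\varepsilon$ small. In this proof $C$ is independent of these three parameters.

*Step 1: the region of concentration.* Extend $m$ by zero. Let $O$ be the union of all balls on which the average of $m$ exceeds $K$. Then $O\subset B_3$, and $m\le K$ on $B_1\setminus O$.

Every $z\in\overline O\setminus\partial B_1$ lies in a ball on which the average exceeds $2^{-N}K$. Indeed, take defining balls of $O$ whose distance to $z$ tends to zero. If their radii do not tend to zero, double a suitable one. Otherwise $m(z)\ge K$ by continuity.

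The maximal inequality now gives $|\overline O|\le C/K$, and we take $K$ so large that this is less than $1$. Choose $f\in C_c^\infty(B_4)$ with
$$1_{\overline O}\le f\le1,\qquad\|f\|_{p_0}\le CK^{-1/p_0}.$$
Let $w,H,H_\varepsilon$ be given by Proposition 3.1.

*Step 2: a Whitney partition.* Let $d(z)=\operatorname{dist}(z,O^c)\le1$. By Vitali's lemma there are points $z_j\in O$, with $r_j=\rho\,d(z_j)$, such that the balls $B_{r_j/5}(z_j)$ are disjoint and the balls $B_{r_j}(z_j)$ cover $O$.

On $B^j=B_{3r_j}(z_j)\subset O$ we have $\rho d\asymp r_j$. So intersecting balls $B^j$ have comparable radii, and their overlap is at most $C$. Dividing the functions $(2-\|z-z_j\|/r_j)_+$ by their sum gives a $C/r_j$-Lipschitz partition of unity $\phi_j$ on $O$.

Put $\omega_j=\zeta\phi_j$, and keep only those $j$ with $\omega_j\not\equiv0$. For these $j$, $B^j\subset B_1$, since its diameter is at most $6\rho$. Also $\sum_j\omega_j=\zeta1_O$. The ball $B_{2d(z_j)}(z_j)$ is not contained in $O$, so
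$$\int_{B^j}m\le K\rho^{-N}|B^j|.\tag{4.1}$$
This gives (i) and (ii) once $K$ and $\rho$ are fixed.

Define
$$c_j=\int\omega_jc\in\mathcal C,\qquad m_j=\ell_b(c_j),\qquad v_j=|c_j-m_j\hat b|\le Cm_j,$$
$$I=\sum_jm_j=\int_O\zeta m,\qquad J=\int_{O^c}\zeta m,\qquad V=\sum_jv_j.$$
Let $b_j$ be the coefficient that Lemma 2.2 assigns to $c_j$, with $b_j=b$ if $c_j=0$. That lemma, Cauchy–Schwarz and $I\le1$ give
$$\sum_j\ell_{b_j}(c_j)\le I-\frac{V^2}C=\int\zeta m-J-\frac{V^2}C.\tag{4.2}$$
The left side is the left side of (iii). We now use the equation to bound $J+V$ from below.

*Step 3: a test function.* Let $v=\sup_{|t|<1}|w|-w$ and $\varphi=\zeta v\ge0$. We have
$$\Theta_e(\zeta v)-\zeta\Theta_ev-v\Theta_e\zeta=\gamma_s\sum_\pm\int_0^\infty\frac{(\zeta(x\pm re)-\zeta(x))\,(v(x\pm re)-v(x))}{r^{1+2s}}\,dr.$$
By Proposition 3.1(a), for $|t|<1$ this is bounded by
$$C\|f\|_{p_0}\,\gamma_s\int_0^\infty\min(r,1)\,r^{-1-s}\,dr\le C\|f\|_{p_0}.$$
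Hence $|P_c\varphi+\zeta P_cw|\le C|c|\,\|f\|_{p_0}$ in $B_1$. Since $c$ is excessive,
$$-\int\zeta(z)\,P_{c(z)}w(z)\,dz\le CK^{-1/p_0}.\tag{4.3}$$

*Step 4: a lower bound for the same integral.* We use Hölder's inequality in the form
$$\int gH\le\|g\|_\infty^{1/p_0}\|g\|_1^{1/p_0'}\|H\|_{p_0}.\tag{4.4}$$
With $g=\zeta m1_{O^c}\le K$, it gives
$$\int_{O^c}\zeta\,|P_{c(z)}w(z)|\,dz\le CJ^{1/p_0'}.\tag{4.5}$$

Next fix $j$ and $y\in B^j$. Since $f=1$ on $B_{d(z_j)}(z_j)$, Proposition 3.1(b) applies on $B^j$. Also $-P_{\hat b}w(y)=1/F(b)\ge1$. Using (b) and then (c),
$$
\begin{aligned}
-\int\omega_j(z)\,P_{c(z)}w(z)\,dz&\ge-P_{c_j}w(y)-C\rho^{1/4}m_j\\
&\ge m_j-C\rho^{1/4}m_j-C\varepsilon m_jH(y)-v_jH_\varepsilon(y).
\end{aligned}
$$
Average over $y\in B^j$ and sum in $j$. By (4.1), the functions
$$\sum_j\frac{m_j}{|B^j|}1_{B^j}\qquad\text{and}\qquad\sum_j\frac{v_j}{|B^j|}1_{B^j}$$
are bounded by $CK\rho^{-N}$. Their integrals are $I\le1$ and $V$. Apply (4.4) to them, with $H$ and $H_\varepsilon$ respectively. Together with (4.3), (4.5) and $J\le J^{1/p_0'}$, this gives
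$$\int\zeta m=I+J\le C\big(K^{-1/p_0}+\rho^{1/4}+\varepsilon\rho^{-N/p_0}\big)+C_{\rho,\varepsilon}(J+V)^{1/p_0'}.\tag{4.6}$$

Choose $K$, $\rho$ and $\varepsilon$, in that order, so that the first term on the right is at most $\alpha/16$. These choices are universal.

If $\int\zeta m>\alpha/8$, then (4.6) gives a universal positive lower bound for $J+V$. So $J+V^2/C\ge\delta\ge\delta\int\zeta m$ for a universal $\delta\in(0,\frac12]$, and (4.2) gives (iii).

If $\int\zeta m\le\alpha/8$, then $\int\zeta m\le(1-\delta)\int\zeta m+\delta\alpha/8$, and (4.2) again gives (iii). ∎

*Proof of Theorem 4.1.* Put $\vartheta=1-\delta/2$ and $\kappa=\delta\alpha/2$. We find a universal $R>1$ such that the following holds for all $k\ge0$, all normalized $b$, and all $c$ excessive in $B_1$:
$$\int_{\{F(c)>R^kM\}}\zeta F(c)\le\vartheta^k\int_{B_1}(\zeta+\kappa)\,\ell_b(c),\qquad M=\frac1{|B_1|}\int_{B_1}\ell_b(c).\tag{$H_k$}$$
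The case $k=0$ follows from $F\le\ell_b$. Assume $(H_k)$. To prove $(H_{k+1})$ we may take $M=1$ and apply Lemma 4.2. Let $\eta\le\frac14$ be a small universal number, chosen below.

By Lemma 2.1 there is $\Phi_j$ such that $\Phi_j^*b_j$ is normalized. Both $b_j$ and $\Phi_j^*b_j$ are balanced, so $\|\Phi_jz\|\asymp\|z\|$. Compose $\Phi_j$ with a dilation so that $W_j=\Phi_jB_1$ satisfies
$$B_{\eta r_j/C}\subset W_j\subset B_{\eta r_j}.$$
The dilation multiplies $\Phi_j^*b_j$ by a positive number, which does not change $\ell_{\Phi_j^*b_j}$.

Put $\zeta_j=\zeta\circ\Phi_j^{-1}$ and $g_j(z)=\sup_{B_{\eta r_j}(z)}\omega_j$. Suppose $g_j(z)>0$. Then $z+W_j\subset B^j$, and
$$\omega_j(y)\le g_j(z)\le\omega_j(y)+C\eta1_{B^j}(y)\qquad(y\in z+W_j).\tag{4.7}$$
These inequalities are trivial if $g_j(z)=0$.

When $g_j(z)>0$, Lemma 4.2(i) bounds the average of $\ell_{b_j}(c)$ over $z+W_j$ by $C\eta^{-N}$. Let $R=\max(C\eta^{-N},2C_*)$ and $E=\{F(c)>R^{k+1}\}$. Apply $(H_k)$ to the field $\Phi_j^*c(z+\Phi_j\,\cdot)$. By (2.3),
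$$\int_E\zeta_j(y-z)F(c(y))\,dy\le\vartheta^k\int(\zeta_j+\kappa1_{W_j})(y-z)\,\ell_{b_j}(c(y))\,dy.$$
Multiply by $g_j(z)/(\alpha|W_j|)$ and integrate in $z$. Since $\int\zeta_j=\alpha|W_j|$, (4.7) gives
$$\int_E\omega_jF(c)\le\vartheta^k\Big(1+\frac\delta2\Big)\int(\omega_j+C\eta1_{B^j})\,\ell_{b_j}(c).$$

Now sum in $j$. We have $E\subset\{m>C_*\}$ and $\ell_{b_j}(c)\le Cm$. Lemma 4.2 therefore gives
$$\int_E\zeta F(c)\le\vartheta^k\Big(1+\frac\delta2\Big)\Big[(1-\delta)\int\zeta m+\frac\kappa4+C\eta\Big].$$
Choose $\eta$, independently of $k$, so that $C\eta\le\kappa/4$. The bracket is then at most $(1-\delta)\int_{B_1}(\zeta+\kappa)m$. Since $(1+\delta/2)(1-\delta)\le\vartheta$, this proves $(H_{k+1})$.

Finally, fix a normalized $b$ and scale $c$ so that $M=1$. Choose $q>1$ with $R^{q-1}\vartheta<1$. Then
$$\int\zeta F(c)^q\le1+2\sum_{k\ge0}R^{(k+1)(q-1)}\vartheta^k\le C.\qquad∎$$

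## 5. Barriers

From now on $p=q/(q-1)$. Duality turns Theorem 4.1 into a single barrier that works for all operators at once.

**Proposition 5.1.**

*(a) For $0\le f\in C_c(Q)$ there is $w\in C_b^\infty(\mathbb R^{1+n})$ with $0\le w\le C_Q\|f\|_p$ and $P_cw\ge F(c)f$ in $Q$ for all $c\in\mathcal C$.*

*(b) For $0\le f\in C_c(\Omega)$ there is $w\in C_b^\infty(\mathbb R^n)$ with $0\le w\le C_\Omega\|f\|_p$ and $L_\psi w\ge D(\psi)f$ in $\Omega$ for all $\psi\in\mathcal S$.*

*Proof.* Assume $f\not\equiv0$. We first treat the domain $B'$ in (a) and the domain $\{|x|<\frac14\}$ in (b).

(a) Let $\pi$ be a probability measure on the compact set $\overline{B_2}\times\{c\in\mathcal C:|c|=1\}$. Suppose that
$$\int P_c\varphi(y)\,d\pi(y,c)\le0\qquad\text{for all }0\le\varphi\in C_c^\infty(B_2).\tag{5.1}$$
Let $\chi_\epsilon$ be an even mollifier supported in $B_\epsilon$, with $\epsilon<1$. Put
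$$c_\epsilon(z)=\int\chi_\epsilon(z-y)\,c\;d\pi(y,c).$$
This field is bounded and continuous, and $\int|c_\epsilon|=1$. Applying (5.1) to $\chi_\epsilon*\varphi$ shows that it is excessive in $B_1$.

By (2.2), $F(c_\epsilon(z))\ge\int\chi_\epsilon(z-y)F(c)\,d\pi$. So Theorem 4.1 gives
$$\int(\chi_\epsilon*f)(y)F(c)\,d\pi\le\int fF(c_\epsilon)\,dz\le C_1\|f\|_p$$
with $C_1$ universal. Letting $\epsilon\to0$, we see that (5.1) implies $\int f(y)F(c)\,d\pi\le C_1\|f\|_p$.

Now consider
$$\mathcal G(\pi,\varphi)=\int\big(P_c\varphi(y)-f(y)F(c)\big)\,d\pi$$
for all probability measures $\pi$ and all $0\le\varphi\in C_c^\infty(B_2)$. If (5.1) fails, then $\sup_\varphi\mathcal G=+\infty$. If it holds, then $\sup_\varphi\mathcal G\ge-C_1\|f\|_p$.

The function $\mathcal G$ is affine in each variable. By (2.2) it is lower semicontinuous in $\pi$, which ranges over a compact convex set. Under these conditions the minimax theorem [F] gives $\sup_\varphi\min_\pi\mathcal G=\min_\pi\sup_\varphi\mathcal G$. Hence some $\varphi$ satisfies
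$$P_c\varphi\ge F(c)f-2C_1\|f\|_p|c|\qquad\text{on }\overline{B_2},\text{ for all }c\in\mathcal C.$$
Taking $c=(1,0)$ gives $\partial_t\varphi\ge-2C_1\|f\|_p$. Since $\varphi=0$ at $t=4$, we get $0\le\varphi\le16C_1\|f\|_p$.

It remains to remove the error term. Fix $g\in C_b^\infty(\mathbb R^n)$ with $g=|x|^2$ for $|x|\le3$ and $g\ge9$ elsewhere. For $|x|\le1$, the second difference of $g$ with increment $re$ equals $2r^2$ if $r\le2$, and is nonnegative if $r>2$. So $\Theta_eg\ge1/C$ there. Thus
$$w=\varphi+C\|f\|_p\,(1+\tanh t+g(x))$$
has the required properties.

(b) Apply (a) to $\chi(t)f(x)$, where $0\le\chi\in C_c(-\frac14,\frac14)$ is fixed and $\int\chi=1$. Take $c=(D(\psi),\psi)$, so that $F(c)=D(\psi)$, and integrate over $|t|<\frac14$. The function $\bar w=\int_{-1/4}^{1/4}w\,dt$ satisfies
$$L_\psi\bar w\ge D(\psi)\big(f-C\|f\|_p\big).$$
Since $D(\psi)\le\nu(S)$, adding $C\|f\|_p\,g$ gives the barrier.

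*General domains.* By John's ellipsoid theorem, $Q\subset z_0+\Phi B'$ for some $z_0$ and some $\Phi(t,x)=(\lambda t,Ax)$ with $\lambda\asymp T$ and $|\det A|\asymp|\widehat\Omega|$. Pull back $f$, take the barrier above, push it forward, and multiply it by $j_\Phi^{-1}$. By (2.3) this proves (a), with constant $Cj_\Phi^{-1}(\lambda|\det A|)^{-1/p}$, which has the form $C_Q$. In (b) the same argument gives the constant $C|\det A|^{2s/n-1/p}$. ∎

## 6. Proofs of the theorems

### Theorem A

In case (i), put $f_0=\big(-\sup_{D(\psi)=1}L_\psi u\big)_+$. Each $L_\psi u$ is continuous in $\Omega$, so $f_0$ is finite and upper semicontinuous. By hypothesis $f_0\le f$ a.e. In case (ii), put $f_0=f$.

In both cases the following holds. If $\phi\in C_b^2(\mathbb R^n)$ and $u-\phi$ has a strict global maximum at $x\in\Omega$, then
$$\sup_{D(\psi)=1}L_\psi\phi(x)\ge-f_0(x).\tag{6.1}$$

Fix an open $\Omega'\Subset\Omega$ and $\epsilon>0$. By upper semicontinuity there is $0\le\tilde f\in C_c(\Omega)$ with $\tilde f>f_0$ on $\overline{\Omega'}$ and $\|\tilde f\|_p\le\|f\|_p+\epsilon$. Let $w$ be its barrier from Proposition 5.1(b).

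Suppose that $u+w$ has a global maximum at some $x\in\Omega'$. Enlarging the multiple of $g$ in the construction, we may assume that $L_\psi w\ge D(\psi)\tilde f+\epsilon'\nu(S)$ for some $\epsilon'>0$. This leaves room for a $C^2$-small perturbation of $w$ that makes the maximum strict and keeps $L_\psi w\ge D(\psi)\tilde f$. Then (6.1) with $\phi=-w$ gives $\tilde f(x)\le f_0(x)$, a contradiction.

Therefore
$$\sup_{\Omega}u\le\sup_{\mathbb R^n\setminus\Omega'}(u+w)\le\sup_{\mathbb R^n\setminus\Omega'}u+C_\Omega(\|f\|_p+\epsilon).$$
Let $\epsilon\to0$ and $\Omega'\uparrow\Omega$, using the upper semicontinuity of $u$. ∎

### Theorem B

Reverse time, so that $u\le0$ at $t=T$. The function $f_0=\big(-\sup_{F(c)=1}P_cu\big)_+$ is finite and upper semicontinuous in $Q$. Taking $c$ proportional to $(1,\psi_z)$ shows that $f_0\le f$ a.e.

Let $Q'=(t_1,t_2)\times\Omega'\Subset Q$. Choose $0\le\tilde f\in C_c(Q)$ with $\tilde f>f_0$ on $\overline{Q'}$ and $\|\tilde f\|_p\le\|f\|_p+\epsilon$. Let $w$ be its barrier from Proposition 5.1(a).

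At each point of $\overline{Q'}$, some $c$ satisfies $P_c(u+w)>0$. So the supremum of $u+w$ over $[t_1,t_2]\times\mathbb R^n$ cannot be attained in $[t_1,t_2)\times\Omega'$. Hence $\sup_{Q'}u$ is at most $C_Q(\|f\|_p+\epsilon)$ plus the supremum of $u$ over the rest of that slab. Let $Q'\uparrow Q$ and $\epsilon\to0$. ∎

### Theorem C

(i) Put $\psi_t(\xi)=\psi(\sigma_t^T\xi)$, so that $D(\psi_t)=|\det\sigma_t|^{2s/n}$. For $w\in C_b^\infty$, Itô's formula shows that
$$w(t,X_t)-\int_0^t(\partial_t+L_{\psi_r})w(r,X_r)\,dr$$
is a local martingale. Take the barriers of Proposition 5.1, localize, and use monotone convergence. This proves both estimates for continuous $f$ and $g$ with compact support in $Q$ and $\Omega$. The weighted occupation measures therefore have densities in $L^{p'}$ with the stated bounds, and the estimates extend to Borel functions.

(ii) Here constants may depend on $Z$, $\sigma$ and $T$. Split the jumps of $Z$ at size $1$. Use Doob's inequality for the small jumps and $1\wedge|\sum y_i|\le\sum|y_i|^s$ for the large ones. For bounded predictable $h$ this gives
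$$\mathbb E\Big[1\wedge\sup_{t\le T}\Big|\int_0^th\,dZ\Big|\Big]\le C\Big(\mathbb E\int_0^T|h|^2dt\Big)^{1/2}+C\,\mathbb E\int_0^T|h|^sdt.\tag{6.2}$$

Set $X^k_t=x$ for $t\le0$. Successively on intervals of length $1/k$, define
$$X_t^k=x+\int_0^t\sigma(r,X^k_{r-1/k})\,dZ_r.\tag{6.3}$$
By (6.2) and Aldous's criterion [JS, Ch. VI], the laws of $(X^k,Z)$ are tight in the Skorokhod space. In particular, the probability that $X^k$ leaves a large ball before time $T$ is small, uniformly in $k$.

Apply part (i) in large balls and use $\inf|\det\sigma|>0$. We obtain a function $\omega$ with $\omega(0+)=0$ such that
$$\mathbb E\int_0^T1_E(t,X^k_{t-1/k})\,dt\le\frac1k+\omega(|E|)\tag{6.4}$$
for all $k$ and all Borel $E\subset[0,T]\times\mathbb R^n$.

By Skorokhod's representation theorem, along a subsequence there are copies $(X^k,Z^k)$ that converge a.s. to a pair $(X,Z)$. The copies still satisfy (6.3) and (6.4). Independence of future increments passes to the limit, so $Z$ is a Lévy process for the filtration generated by $(X,Z)$. Almost surely, $X^k_{t-1/k}\to X_t=X_{t-}$ for a.e. $t$. By Fatou's lemma,
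$$\mathbb E\int_0^T1_E(t,X_{t-})\,dt\le\omega(|E|)\qquad\text{for open }E.\tag{6.5}$$

By the theorems of Lusin and Tietze, there is a continuous $\tilde\sigma$, with the same bound as $\sigma$, that equals $\sigma$ outside an open set $E$ of arbitrarily small measure. At every time $t\le T$ at which $(X,Z)$ is a.s. continuous,
$$\int_0^t\tilde\sigma(r,X^k_{r-1/k})\,dZ^k_r\longrightarrow\int_0^t\tilde\sigma(r,X_{r-})\,dZ_r\quad\text{in probability}.$$
To see this, take a partition of $[0,t]$ by such times $t_i$. On $(t_i,t_{i+1}]$ replace the integrands by $\tilde\sigma(t_i,X^k_{t_i})$ and $\tilde\sigma(t_i,X_{t_i})$. The resulting finite sums converge a.s. By (6.2) and dominated convergence, the errors vanish when first $k\to\infty$ and then the mesh tends to zero.

By (6.2), (6.4) and (6.5), replacing $\tilde\sigma$ by $\sigma$ on either side causes an error that vanishes in probability when first $k\to\infty$ and then $|E|\to0$. So we may pass to the limit in (6.3):
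$$X_t=x+\int_0^t\sigma(r,X_{r-})\,dZ_r.$$
This holds for a dense set of $t$, and by right continuity for all $t$. ∎
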